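\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}
\newcommand{\C}{\mathbb C}
\newcommand{\E}{\mathbb E}
\newcommand{\Pp}{\mathbb P}
\newcommand{\I}{\mathcal I}
\newcommand{\B}{\mathcal B}
\newcommand{\cc}{\mathsf c}
\newcommand{\ee}{\mathsf e}
\newcommand{\mm}{\mathsf m}
\newcommand{\ww}{\mathsf w}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}

\begin{document}
\title[Brown measures of a pencil and the Mabuchi energy]{The Brown measures of a Ginibre pencil: large deviations and the Mabuchi energy}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $G$ be an $n\times n$ Ginibre matrix. The function $\frac1n\log|\det(z-G-\zeta G^*)|^2$ records the eigenvalues of all complex linear combinations of two independent GUE matrices. We prove that it satisfies a full large deviation principle at speed $n^2$. The rate function is the lower semicontinuous envelope of an explicit functional, a Mabuchi K-energy, whose main term is the entropy of a complex Monge--Amp\`ere measure.

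We deduce joint large deviations for the spectra of any number of real linear combinations, and an upper bound for the free entropy of two variables in terms of Brown measures. For free variables with semicircular components the bound is an equality, and the potential of the Brown measures defines a scalar-flat K\"ahler metric.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

\subsection{Pencils of random matrices}

The eigenvalues of one GUE matrix have an explicit joint density. It leads to the large deviation principle of Ben Arous and Guionnet \cite{BAG} and to Voiculescu's formula \cite{V1} for the free entropy of one variable. Both are governed by the logarithmic energy
\[
\Sigma(\nu)=\iint\log|z-z'|\,d\nu(z)\,d\nu(z').
\]
Much less is known for two matrices.

Hall and Ho \cite{HH} computed the Brown measure of $x_0+i\sigma_t$, where $x_0$ is self-adjoint and $\sigma_t$ is a free semicircular element. They found that a natural map carries this measure to the law of $x_0+\sigma_t$. Such a relation suggests studying all linear combinations of two Hermitian matrices $A$ and $B$ together. With $G=A+iB$, these combinations are, up to scalars, the matrices
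\[
G_\zeta=G+\zeta G^*=(1+\zeta)A+i(1-\zeta)B
\]
and their adjoints, where $|\zeta|\le1$. Their eigenvalues lie on one plane curve, the \emph{spectral curve} $\det(z-G_\zeta)=0$. We compute the law of this curve and its large deviations, and so find the functional that replaces $\Sigma$ for a pencil.

\subsection{Statement of results}

Let $\Pp$ be the Ginibre law, with density proportional to $e^{-n\Tr GG^*}$, and let $\tr=\frac1n\Tr$. For an element $x$ of a tracial von Neumann algebra, put $x_\zeta=x+\zeta x^*$ and
\[
u_x(\zeta,z)=\tau\big[\log|z-x_\zeta|^2\big].
\]
The Brown measure of $x_\zeta$ is $\nu_\zeta=\frac1{4\pi}\Delta_zu_x$. For a matrix, $u_G=\frac1n\log|\det(z-G_\zeta)|^2$. We regard $u_x$ as a point of the space $\mathcal X$ of plurisubharmonic functions on $\Omega=\{|\zeta|<1\}\times\C$, with the $L^1_{\rm loc}$ topology.

Call $u\in\mathcal X$ \emph{bounded} if it is a limit of functions $u_{G_k}$ with $\sup_k\|G_k\|<\infty$. Such a function has boundary measures $\nu_\zeta$ for $|\zeta|=1$ (Section \ref{formal}). Let $\overline\Sigma(u)$ and $m_2(u)$ be the averages over the unit circle of $\Sigma(\nu_\zeta)$ and of $\frac12\int|z|^2d\nu_\zeta$. Thus $m_2(u_x)=\tau(x^*x)$. Let
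\[
D_u=u_{z\bar z}u_{\zeta\bar\zeta}-|u_{z\bar\zeta}|^2,
\]
computed from the absolutely continuous part of the complex Hessian. Define
\begin{equation}\label{rate}
\I(u)=m_2(u)-1+\frac1{\pi^2}\int_\Omega D_u\log D_u-\frac32\,\overline\Sigma(u)
\end{equation}
if $\rho_u=4D_u/\pi^2$ is a probability density on $\Omega$. Otherwise put $\I(u)=+\infty$.

Call $x$ \emph{embeddable} if it is a limit in $*$-distribution of matrices of bounded norm. Call $u$ \emph{regular} if $u=u_{x+\sqrt t\cc}$, where $t>0$, $x$ is embeddable, and $\cc$ is a standard circular element $*$-free from $x$. Regular functions are dense among bounded ones.

\begin{theorem}\label{main}
Under $\Pp$, the function $u_G$ satisfies a large deviation principle in $\mathcal X$ at speed $n^2$, with good rate function
\[
I(u)=\liminf_{v\to u,\ v\ \mathrm{regular}}\I(v).
\]
Furthermore, $I(u)=\I(u)<\infty$ for every regular $u$, and $I(u)\ge\I(u)$ for every bounded $u$.
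\end{theorem}

The first consequence concerns Hermitian matrices only. It needs no convexity or smallness assumption.

\begin{corollary}\label{real}
Let $A=\re G$ and $B=\im G$, and let $\alpha_j,\beta_j$ be real, $1\le j\le k$. The spectral measures of the matrices $\alpha_jA+\beta_jB$ jointly satisfy a large deviation principle at speed $n^2$. Its rate is the minimum of $I$ over all $u$ with the corresponding boundary measures. In particular, for bounded continuous functions $V_j$, the free energy
\[
\frac1{n^2}\log\E\exp\Big(-n\sum_j\Tr V_j(\alpha_jA+\beta_jB)\Big)
\]
converges.
\end{corollary}

The next result concerns Voiculescu's microstates free entropy $\chi$. We know from Theorem \ref{main} that regular functions have finite entropy, and we show in Lemma \ref{reg} that they are smooth and strictly plurisubharmonic on an open set $\B$ carrying the measure $\rho_u$.

\begin{theorem}\label{flat}
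Let $a,b$ be bounded self-adjoint elements and let $u=u_{a+ib}$.
\begin{enumerate}
\item If $\chi(a,b)>-\infty$, then $\rho_u$ is a probability density and
\[
\chi(a,b)\le\log(\pi e)-\frac1{\pi^2}\int_\Omega D_u\log D_u+\frac32\,\overline\Sigma(u).
\]
\item Suppose $a+ib=a_0+ib_0+\sqrt t\cc$, where $t>0$, $a_0$ and $b_0$ are self-adjoint, and $a_0,b_0,\cc$ are $*$-free. Then equality holds, and the K\"ahler metric $i\partial\bar\partial u$ on $\B$ has scalar curvature zero:
\[
\sum_{j,k}u^{j\bar k}\,\partial_j\bar\partial_k\log D_u=0.
\]
\end{enumerate}
\end{theorem}

The first variation of $\int D_u\log D_u$ is the scalar curvature, up to a constant factor. This is the defining property of Mabuchi's K-energy \cite{Mab}, and it explains our terminology.

Some questions remain open. We do not prove that $I=\I$ at every bounded $u$. Our theorem does not give large deviations for all mixed moments of $A$ and $B$. Also, the topology of $\mathcal X$ averages over $\zeta$ inside the disk, so only the boundary measures can be prescribed one at a time.

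\subsection{Method of proof}

The density of the spectral curve is the volume of a real torus in its Jacobian (Section \ref{law}). This volume is a Pfaffian, and expanding the Pfaffian replaces the curve by about $n^2/4$ points of $\Omega$ through which it passes. These points behave as free particles, so Sanov's theorem produces an entropy. Section \ref{upper} shows that their density must be $\rho_u$, which gives the upper bound.

For the lower bound we choose the points and construct a curve through them that comes from a Hermitian pair. Section \ref{lower} does this near regular functions. Section \ref{general} shows that adding a little noise to a rare configuration hardly changes $u_G$, so regular functions suffice. That step combines the differential equation of \cite{HH} with an estimate on eigenvalue condition numbers.

\subsection{Comparison to previous results}

For the eigenvalues of $G$ alone, large deviations are due to Ben Arous and Zeitouni \cite{BAZ}. Spherical integrals \cite{GZ} handle the interaction $\Tr AB$. The three spectra of $A$, $B$ and $A+B$ are studied in \cite{BGH} and, through hives, in \cite{NS}. For general joint laws, Biane, Capitaine and Guionnet \cite{BCG} proved upper and lower bounds, and convex potentials are well understood \cite{Jek}. A full principle for joint laws is not available; see \cite{GHR}, which treats extreme eigenvalues. We know of no earlier full principle for four or more linear combinations, or for the nonnormal members of a pencil. The typical eigenvalue distribution of an arbitrary polynomial in GUE matrices was recently identified in \cite{CKMYZ}.

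Several of our tools are due to others. The description of isospectral pairs by line bundles is classical \cite{Bea,Vin}. Using points of the spectral curve as coordinates is Sklyanin's separation of variables \cite{Skl}, and Kenyon and Okounkov \cite{KO} computed volumes of spaces of Harnack curves. Berman \cite{Ber} obtained the Mabuchi energy as a rate function for certain point processes on algebraic varieties. Our use of the submean inequality in Lemma \ref{points} follows an idea of his. Regularization by Gaussian noise goes back to \'Sniady \cite{Sn}, and the truncation in Section \ref{general} is of the kind used in \cite{BB}. For Brown measures we rely on the extensions of \cite{HH} by Zhong \cite{Zh} and by Belinschi, Yin and Zhong \cite{BYZ}.

\section{The Brown measure formalism for a pencil}\label{formal}

The letters $C$ and $c$ denote positive constants independent of $n$. Put
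\[
u_x^\eta=\tau\big[\log(|z-x_\zeta|^2+\eta^2)\big].
\]
The function $u_x$ is plurisubharmonic on $\C^2$, has logarithmic growth, and satisfies
\[
u_x=\log|\zeta|^2+u_x\circ\sigma,\qquad\sigma(\zeta,z)=(1/\bar\zeta,\bar z/\bar\zeta).
\]
Every bounded $u$ extends to $\C^2$ with these properties. A smooth plurisubharmonic function that is at most $\log(1+|\zeta|^2+|z|^2)+C$ has $\int D\le\pi^2/2$. Mollification, Fatou's lemma and the symmetry therefore give
\begin{equation}\label{mass}
\int_\Omega\rho_u\le1 .
\end{equation}

The topology of $\mathcal X$ is generated by the functionals $\ell_\phi(u)=\int\phi u$, with $0\le\phi\in C_c^\infty(\Omega)$. We have $\ell_\phi(u_x)=\iint\varphi(\zeta,z)\,d\nu_\zeta(z)\,d^2\zeta$, where $\varphi$ is Lipschitz in $z$. The closure $\mathcal X_K$ of $\{u_G:\tr GG^*\le K\}$ is compact, so the laws of $u_G$ are exponentially tight.

If $|\zeta_0|=1$, then $\zeta_0^{-1/2}G_{\zeta_0}$ is Hermitian. Kahan's inequality \cite{Kah} gives, for the Wasserstein distance,
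\begin{equation}\label{kahan}
W_2(\nu_\zeta,\nu_{\zeta_0})\le\sqrt{2\tr GG^*}\,|\zeta-\zeta_0| .
\end{equation}
Thus $\nu_{\zeta_0}$ is uniformly approximated by averages of $\nu_\zeta$ over small disks in $\{|\zeta|<1\}$. It therefore extends to a weakly continuous function of $u\in\mathcal X_K$. This defines the boundary measures.

Fix an angle $\vartheta$, and let $E(\zeta)=e^{i\vartheta}+e^{-i\vartheta}\zeta^3$, with zeros $\zeta_1,\zeta_2,\zeta_3$. We first work with
\[
\I_E(u)=m_2(u)-1+\frac1{\pi^2}\int_\Omega D_u\log(D_u|E|^2)-\frac12\sum_{k=1}^3\Sigma(\nu_{\zeta_k}),
\]
again set to $+\infty$ unless $\int\rho_u=1$. The average of $\I_E$ over $\vartheta$ is $\I$.

\section{The differential equation and regular potentials}

\subsection{The differential equation}

The symbols $\nabla$ and $\Delta$ without a subscript refer to the variable $G\in\C^{n^2}$. Let $Y=z-G_\zeta$ and $q=\eta\tr(Y^*Y+\eta^2)^{-1}$, so that $\partial_\eta u_G^\eta=2q$. Expanding the logarithm to second order gives
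\begin{equation}\label{pde}
\frac1{4n}\Delta u^\eta_G=(1+|\zeta|^2)q^2-2\re\big[\zeta(\partial_zu_G^\eta)^2\big].
\end{equation}
This is the equation of \cite[Theorem 3.1]{HH} for our noise; it is exact at finite $n$.

The function $\partial_zu^\eta_G$ is the Cauchy transform of a probability measure. For a smooth compactly supported $\phi$, the integral $\int\phi(z)(z-a)^{-1}(z-b)^{-1}d^2z$ is a difference quotient of a Lipschitz function. Hence
\begin{equation}\label{cauchy}
\Big|\int\phi\,(\partial_zu_G^\eta)^2\,d^2z\Big|\le C_\phi .
\end{equation}

\begin{lemma}\label{weg}
Suppose $G$ has density $e^{-W}$ with $\E|\nabla W|^2\le Nn^3$, where $N\ge1$. For $0\le\phi\in C_c^\infty(\C)$, $|\zeta|\le1$ and $\eta\le1$,
\[
\E\int\phi\,(u_G^\eta-u_G)\,d^2z\le C_\phi N^{1/3}\eta^{2/3}.
\]
\end{lemma}

\begin{proof}
Let $y=\E\int\phi q$. We have $|\nabla u_G^\eta|^2\le Cq/(n\eta)$. Integrate \eqref{pde} against $\phi$, take expectations, and integrate by parts in $G$. With \eqref{cauchy} and Cauchy--Schwarz, this gives $y^2\le C+C(Ny/\eta)^{1/2}$. So $y\le C(N/\eta)^{1/3}$. Now integrate in $\eta$.
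\end{proof}

Let $\Gamma$ be a Ginibre matrix. Suppose matrices $x_n$ of bounded norm converge in $*$-distribution to $x$. Lemma \ref{weg} and asymptotic freeness show that
\begin{equation}\label{lln}
u_{x_n+\sqrt t\Gamma}\to u_{x+\sqrt t\cc}\quad\text{in probability.}
\end{equation}

\subsection{The push-forward map}

Let $u=u_{x+\sqrt t\cc}$ and $s=t(1+|\zeta|^2)$. Define
\begin{gather*}
\Psi(\zeta,\lambda)=\max_{\varepsilon\ge0}\Big\{\tau\big[\log(|\lambda-x_\zeta|^2+\varepsilon)\big]-\frac\varepsilon s\Big\},\\
\Theta(\zeta,\lambda)=(\zeta,\lambda+2t\zeta\Psi_\lambda).
\end{gather*}
Let $\Xi\subset\Omega$ be the bounded open set on which the maximizer $\varepsilon$ is positive. On $\Xi$ we have $\tau[(|\lambda-x_\zeta|^2+\varepsilon)^{-1}]=1/s$, and $\Psi$ is real analytic. We use the following results of \cite[Section 1.2]{Zh} and \cite[Section 7]{BYZ}.
\begin{itemize}
\item[(a)] $\Psi(\zeta,\cdot)$ is the potential of the Brown measure of $x_\zeta+\sqrt s\cc$. This measure is absolutely continuous, and $\Theta$ pushes it forward to the Brown measure of $(x+\sqrt t\cc)_\zeta$.
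\item[(b)] At points of $\Xi$ where $\Theta$ is nonsingular, $u\circ\Theta=\Psi+\re(2t\zeta\Psi_\lambda^2)$.
\item[(c)] For $\eta>0$, subordination writes $q=\frac12\partial_\eta u^\eta$ as $v\,\tau[(|\lambda-x_\zeta|^2+v^2)^{-1}]$ for some $\lambda$, with $v=\eta+sq$.
\end{itemize}

The measure in (a) is carried by $\Xi$. Indeed, off $\Xi$ we have $\Psi=u_x$, so the two Laplacians have the same density almost everywhere on that set. This density vanishes, because Weyl's inequality bounds $\int|\lambda-z|^{-2}d\nu_\zeta(z)$ by $\tau[|\lambda-x_\zeta|^{-2}]\le1/s$ there.

\begin{lemma}\label{reg}
Let $\mu$ be the measure with density $\rho_u$.
\begin{enumerate}
\item We have $0\le u^\eta-u\le2\eta/\sqrt t$. In particular, $u$ is locally H\"older continuous on $\C^2$, with exponent $1/2$.
\item $|\ell_\phi(u)-\ell_\phi(u_x)|\le\ell_\phi(u_x^{\sqrt{2t}}-u_x)+C_\phi\sqrt t$.
\item There is a bounded open set $\B\subset\Omega$ carrying $\mu$ on which $u$ is smooth and strictly plurisubharmonic. The integral $\int\rho_u|\log\rho_u|$ is finite.
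\item Suppose $x$ is a matrix, and let $d$ be the distance to $\partial\B$. On $\B$, the quantities $1/D_u$, $|\nabla^2u|$ and $|\nabla^3u|$ are at most $Cd^{-C}$. Also $\mu(d<\delta)\le C\delta^{1/5}$.
\item Suppose $x_k\to x$ in $*$-distribution with bounded norms, and that the corresponding measures $\mu_k$ and $\mu$ have mass one. Then $u_k\to u$ locally uniformly, the convergence is smooth on compact subsets of $\B$, and $\I(u_k)\to\I(u)$.
\end{enumerate}
\end{lemma}

\begin{proof}
By (c), $q\le1/v\le1/(sq)$. This proves Point 1, since $u^\eta$ is locally $C/\eta$-Lipschitz. For Point 2, note that $\varepsilon\le s\le2t$, so $u_x\le\Psi\le u_x^{\sqrt{2t}}$. Also $|\Psi_\lambda|\le s^{-1/2}$, so $\Theta$ moves points by at most $\sqrt{2t}$. Now use (a).

To study $\Theta$, put $Y=\lambda-x_\zeta$, $H=Y^*Y+\varepsilon$, and
\[
\mathbf Y=\begin{pmatrix}Y&-\sqrt\varepsilon\\ \sqrt\varepsilon&Y^*\end{pmatrix}.
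\]
On $\Xi$ the normalized $L^2$ norm of $\mathbf Y^{-1}$ is $s^{-1/2}$. Its entrywise trace is the quaternion with components $\Psi_\lambda$ and $\sqrt\varepsilon/s$. For two values $\lambda,\lambda'$, the resolvent identity gives
\[
|\Psi_\lambda(\lambda)-\Psi_\lambda(\lambda')|^2+\frac{(\sqrt\varepsilon-\sqrt{\varepsilon'})^2}{s^2}\le\frac{|\lambda-\lambda'|^2+(\sqrt\varepsilon-\sqrt{\varepsilon'})^2}{s^2}.
\]
So $\Psi_\lambda$ is $1/s$-Lipschitz in $\lambda$. Hence $\Theta$ is injective on $\Xi$, and its Jacobian $J$ satisfies $(1-|\zeta|)^4/4\le J\le4$. Differentiating (b), we find
\[
\Theta^*(\partial u)=\partial\Psi+d(t\zeta\Psi_\lambda^2).
\]
Thus $\Theta$ pulls $\partial\bar\partial u$ back to $\partial\bar\partial\Psi$, and $J\cdot D_u\circ\Theta=D_\Psi$.

The real Hessian of $\Psi$ is bounded on $\Xi$ in terms of $t$ and $\|x\|$. To see this, let $F=\tau[\log H]$. Its second derivatives in $(\zeta,\lambda)$ are at most $C\tau[H^{-1}]=C/s$. Its mixed derivatives with $\varepsilon$ are at most $C(\tau[H^{-2}]/s)^{1/2}$. Finally, $-F_{\varepsilon\varepsilon}=\tau[H^{-2}]\ge s^{-2}$. Implicit differentiation of the maximizer gives the bound. It follows that
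\begin{equation}\label{layer}
D_\Psi\le C,\qquad D_u\le C(1-|\zeta|)^{-4},\qquad\mu(|\zeta|>1-\delta)\le C\delta .
\end{equation}
Here we used that $u_{z\bar z}$, and hence $D_u$, vanishes almost everywhere off $\Theta(\Xi)$. Point 3 follows with $\B=\Theta(\Xi)\cap\{D_u>0\}$.

If $x$ is a matrix, then $\B$ and the derivatives of $u$ on $\B$ are semialgebraic. The \L ojasiewicz inequality gives the pointwise bounds in Point 4. The set $\{d<\delta\}$ has volume $O(\delta)$, and \eqref{layer} gives the last bound.

In Point 5, uniform convergence follows from Point 1, and it implies convergence of $\overline\Sigma$. The implicit function theorem gives $\Psi_k\to\Psi$ smoothly on compact subsets of $\Xi$. Since all masses equal one, a large such subset carries nearly all the mass of each $D_{\Psi_k}$. We have $\int D_u\log D_u=\int_\Xi D_\Psi\log(D_\Psi/J)$, and the bounds on $D_\Psi$ and $J$ make the remaining contribution uniformly small.
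\end{proof}

\subsection{Matrix approximations}

\begin{lemma}\label{sample}
Let $x$ be a matrix and $u=u_{x+\sqrt t\cc}$. There are $R$, $c>0$ and $n\times n$ matrices $G_n$, converging in $*$-distribution to $x+\sqrt t\cc$, with $2\|G_n\|\le R-1$ and the following properties for large $n$. Here $\Pi=\{|\zeta|\le1,\ |z|\le R+1\}$ and $\eta=n^{-1/10}$.
\begin{enumerate}
\item On $\Pi$, both $u_{G_n}^\eta$ and $u_{G_n}^{2\eta}$ are within $n^{-c}$ of $u$.
\item $\|u_{G_n}-u\|_{L^1(\Pi)}\le n^{-c}$.
\item For $|\zeta|=1$, the eigenvalues of $(G_n)_\zeta$ are separated by $\gamma=n^{-C}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Take a direct sum of copies of $x$ and a zero block of bounded size, and add $\sqrt t\Gamma$. We show that each property holds with probability tending to one.

By \cite[Theorem 2.8]{BBH}, the expected resolvent of the Hermitization at $i\eta$ differs from that of the free model by $O(n^{-1}\eta^{-5})$. Integrate in $\eta$, and use Gaussian concentration on a net and Lemma \ref{reg}(1). This gives Point 1. Point 2 then follows from Lemma \ref{weg}.

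Suppose a Hermitian matrix $H$ has two eigenvalues within $\delta$ of $y\in\mathbb R$. Their spectral projection has a principal $2\times2$ block that is at least $n^{-2}$, by Cauchy--Binet. The corresponding block of $(H-y-i\delta)^{-1}$ then has an inverse of norm at most $2\delta n^2$. By the Schur complement formula, this inverse is the block of $H$ plus a term depending only on the other entries. For our $H$ the event therefore has probability at most $n^C\delta^4$. A net of $O(\delta^{-2})$ pairs $(\zeta,y)$ gives Point 3.
\end{proof}

\section{The law of the spectral curve}\label{law}

\subsection{The density}

Let $n\ge3$ and $P_G=\det(z-G_\zeta)$. For any polynomial $P$ of degree $n$, write $u_P=\frac1n\log|P|^2$. For a polynomial $Q$ regarded as having degree $d$, put $Q^\sigma=\zeta^d\,\overline{Q\circ\sigma}$. We call $Q$ \emph{real} if $Q^\sigma=Q$. Both $P_G$ and $E$ are real.

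A real polynomial $P$ of degree $n$, monic in $z$, is \emph{strictly hyperbolic} if for $|\zeta|=1$ its roots are distinct and lie on $\zeta^{1/2}\mathbb R$. Let $\mathcal H_n$ be the set of such $P$ whose projective curve $\mathcal C$ is smooth. Then $P_G\in\mathcal H_n$ for almost every $G$.

The curve has genus $g=(n-1)(n-2)/2$. It is the double of $\mathcal C_+=\mathcal C\cap\{|\zeta|\le1\}$. The surface $\mathcal C_+$ has $r=\lceil n/2\rceil$ boundary circles and genus $h=(g-r+1)/2$, so $h\sim n^2/4$.

Let $V$ be the $g$-dimensional space of real polynomials of degree at most $n-3$. For $p\in\mathcal C$, put
\[
e_p(Q)=\frac{Q(p)}{P_z(p)},\qquad\omega_Q=-i\,e_p(Q)\,d\zeta,\qquad\alpha_Q=\im\omega_Q .
\]
The forms $\omega_Q$, $Q\in V$, are the holomorphic differentials on $\mathcal C$ that are real along $\partial\mathcal C_+$. Thus $Q\mapsto\alpha_Q$ identifies $V$ with $H^1(\mathcal C_+,\partial\mathcal C_+;\mathbb R)$, by harmonic representatives. Let $\Lambda\subset V$ be the integer lattice. Let $\mathcal V(P)$ be the reciprocal of its covolume for a fixed Lebesgue measure $dQ$.

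\begin{theorem}\label{density}
The map $G\mapsto P_G$ pushes Lebesgue measure forward to $c_n\mathcal V(P)\,dP$ on $\mathcal H_n$, where $c_n$ depends only on $n$.
\end{theorem}

\begin{proof}
Consider complex pairs $(G_1,G_2)$ for which $P=\det(z-G_1-\zeta G_2)$ defines a smooth curve. The group $PGL_n$ acts freely on them. Conjugacy classes with a given $P$ correspond bijectively, through the cokernel, to line bundles of degree $g-1$ outside the theta divisor \cite[Proposition 3.1]{Bea}. The resulting map from the quotient to the relative Picard variety, with its theta divisor removed, is a bijective morphism of smooth varieties. Hence it is an isomorphism.

The standard volume form on pairs descends to a nowhere vanishing algebraic form on the quotient. A second such form is $dP\wedge\omega_1\wedge\dots\wedge\omega_g$, where the $\omega_j$ come from monomials and are viewed as invariant forms on the Jacobian. On each fiber, the divisor of their ratio is a multiple of the irreducible ample theta divisor. So the ratio is constant on fibers, and it is a constant times a power of the discriminant of $P$.

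Under scaling of the pair, the first form has weight $2n^2$. The second has weight
\[
\tfrac13n(n+1)(n+2)-\tfrac13n(n-1)(n-2)=2n^2 .
\]
The discriminant has positive weight, so the ratio is constant.

Now restrict to $G_2=G_1^*$, and integrate over the unitary orbits. The involution $(G_1,G_2)\mapsto(G_2^*,G_1^*)$ acts on line bundles by $L\mapsto K_{\mathcal C}\otimes\overline{\sigma^*L}^{\,-1}$ \cite{Vin}. The unitary classes with a given $P$ form a compact $g$-dimensional manifold in its fixed set. They are therefore a union of cosets of the torus $iV^*/H_1(\mathcal C;\mathbb Z)^-$, where the superscript denotes the $\sigma$-antiinvariant part.

The number of cosets is a positive constant. Indeed, the map to $\mathcal H_n$ is a proper submersion, and $\mathcal H_n$ is connected: strictly hyperbolic polynomials form a connected open set \cite{Nuij}, in which singular curves have codimension two.

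Finally, the doubles of relative cycles of $\mathcal C_+$ span a subgroup of $H_1(\mathcal C;\mathbb Z)^-$ whose index depends only on $n$. The periods of $\omega_Q$ over them are $2i$ times the periods of $\alpha_Q$. Thus the torus has volume a constant times $\mathcal V(P)$.
\end{proof}

\subsection{Two formulas for the volume}

On $V$ we have the norm and the intersection form
\[
\|Q\|_P^2=\int_{\mathcal C_+}|e_p(Q)|^2\,d^2\zeta,\qquad
\beta(Q,Q')=\int_{\mathcal C_+}\alpha_Q\wedge\alpha_{Q'} .
\]
Up to sign, $\beta=\int_{\mathcal C_+}\re e_p\wedge\im e_p\,d^2\zeta$. Let $\pm ic_1,\dots,\pm ic_h$ be its nonzero eigenvalues relative to $\|\cdot\|_P$. Then $0<c_j\le1$.

Let $f_1,\dots,f_{r-1}$ be the harmonic measures of all but one of the boundary circles. Let $b_j(Q)$ be the integral of $\omega_Q$ over the $j$th circle. The forms $df_j$ are a basis of $\Lambda\cap\ker\beta$, and $\beta$ is unimodular on the quotient lattice. Let $\kappa(P)$ be the Gram determinant of the $df_j$. By Green's formula, it also equals $|\det b_i(df_j)|$. Evaluating on a basis of $\Lambda$, we obtain
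\begin{align}
\kappa\,\mathcal V\,dQ&=\Big|\frac{\beta^h}{h!}\wedge b_1\wedge\dots\wedge b_{r-1}\Big|,\label{pf}\\
\mathcal V\,dQ&=\kappa^{-1/2}\prod_jc_j\;d\mathrm{vol}_P,\label{hodge}
\end{align}
where $d\mathrm{vol}_P$ is the volume element of $\|\cdot\|_P$.

Polynomials with given spectra $\lambda^{(k)}$ at the three points $\zeta_k$ form an affine space $P+EV$, which we call a \emph{slice}. The three spectra satisfy one linear relation, between their traces. Up to a constant,
\begin{equation}\label{van}
dP=\prod_{k=1}^3|\mathrm{Van}(\lambda^{(k)})|\,d\lambda\,dQ ,
\end{equation}
where $\mathrm{Van}$ is the Vandermonde determinant and $d\lambda$ is Lebesgue measure on that hyperplane.

When $P$ moves within a slice, a point $p=(\zeta,z)$ of the curve with $\zeta$ fixed moves by $dz=-E(\zeta)e_p(dQ)$. Consequently,
\begin{equation}\label{sov}
|\re e_p\wedge\im e_p|\,d^2\zeta=d\mm(p),\qquad d\mm=\frac{d^2\zeta\,d^2z}{|E(\zeta)|^2}.
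\end{equation}

We collect the normalizations in one sequence $a_n$. The Ginibre density of $P$ is $Z_ne^{-n^2\tr GG^*}\mathcal V$ times the right side of \eqref{van}, for a constant $Z_n$. Note that $\tr GG^*$ is a function of $P$. Put
\[
a_n=\frac1{n^2}\log\frac{Z_n}{h!}-1-\frac14\log\frac4{\pi^2}.
\]
We will see that $a_n\to0$.

\section{The upper bound}\label{upper}

\begin{proposition}\label{up}
For every bounded $u$ and every $R$,
\[
\inf_{U\ni u}\limsup_n\Big(\frac1{n^2}\log\Pp(u_G\in U,\ \|G\|\le R)-a_n\Big)\le-\I_E(u),
\]
where $U$ ranges over neighborhoods of $u$.
\end{proposition}

We need two lemmas.

\begin{lemma}\label{cap}
Outside an event of probability $e^{-n^3}$, the bound $\|G\|\le R$ implies $\kappa(P_G)\ge n^{-Cn}$.
\end{lemma}

\begin{proof}
The discriminant of $P_G$ in $z$ defines a binary form in $\zeta$. The discriminant of that form is a nonzero polynomial in the entries of $G$ and $\bar G$, with integer coefficients and degree at most $2n^4$. By the Carbery--Wright inequality \cite{CW}, it exceeds $e^{-Cn^8}$ outside an event of probability $e^{-n^3}$. For $\|G\|\le R$, the branch points of $\zeta:\mathcal C\to\mathbb P^1$ are then at mutual chordal distance at least $e^{-n^9}$.

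Remove much smaller disks about the branch points, and take a Whitney decomposition of what remains. Its lift joins any two boundary points of $\mathcal C_+$ by a chain of at most $n^C$ unbranched disks. On each disk, the mean value inequality bounds the oscillation of a primitive of $\alpha_Q$ by $C\|Q\|_P$.

A nonzero element of $\Lambda\cap\ker\beta$ has a primitive that takes two different integer values on the boundary. Its norm is therefore at least $n^{-C}$. Minkowski's theorem completes the proof.
\end{proof}

If $\|G\|\le R$, then $\mathcal C_+$ lies in the compact set
\[
\Omega_R=\{(\zeta,y+\zeta\bar y):|\zeta|\le1,\ |y|\le R\},
\]
by the numerical range. Its $z$-sections have area $\pi R^2(1-|\zeta|^2)$, so $\mm(\Omega_R)<\infty$. Let $\mathcal T_n(U)\subset\Omega_R^h$ be the set of $h$-tuples lying on some curve $P_G=0$ with $\|G\|\le R$ and $u_G\in U$.

\begin{lemma}\label{sanov}
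The quantity $\inf_U\limsup_nh^{-1}\log\mm^h(\mathcal T_n(U))$ is $-\infty$ unless $\int\rho_u=1$. In that case it is at most $-\int\rho_u\log(\rho_u|E|^2)$.
\end{lemma}

\begin{proof}
Suppose the quantity is finite. By compactness, there is a probability measure $\mu$ on $\Omega_R$ such that the quantity is unchanged when we restrict to tuples whose empirical measure lies in any given neighborhood of $\mu$. By Sanov's theorem it is at most $-\int\log(d\mu/d\mm)\,d\mu$. In particular, $\mu$ has a density $f$. By \eqref{mass}, it suffices to prove that $f\le\rho_u$ almost everywhere.

Suppose $f(p_0)>\rho_u(p_0)$, where $p_0\in\Omega$ is a Lebesgue point of $f$ and of the measure $i\partial\bar\partial u$. Choose unitary coordinates in which the Hessian at $p_0$ is $H(y)=H_1|y_1|^2+H_2|y_2|^2$. The blow-ups of $i\partial\bar\partial u$ converge weakly to $i\partial\bar\partial H$. Weakly convergent closed positive currents have locally $L^1$-convergent potentials. So there are holomorphic functions $k_\varrho$ with
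\begin{equation}\label{blow}
\varrho^{-2}\big(u(p_0+\varrho y)-2\re k_\varrho(y)\big)\to H(y)\quad\text{in }L^1\text{ on }\{|y_i|<2\}
\end{equation}
as $\varrho\to0$. Fix a small $\epsilon$ and then a small $\varrho$. Put $N=n\varrho^2$, and let $\mathcal D$ be the unit bidisk in the variable $y$.

Let $\mathcal F$ be the set of holomorphic functions on $(1+\epsilon)\mathcal D$ with $|F|^2\le e^{N(H+\epsilon^3)}$. By Hartogs' lemma, $P_Ge^{-nk_\varrho}\in\mathcal F$ whenever $u_G$ is close enough to $u$.

Truncate the Taylor series of $F\in\mathcal F$ at degree $d_i=\lceil N(H_i(1+\epsilon)^2+\epsilon)\rceil$ in $y_i$. Apply Cauchy's estimate on the circles of radius $(1+\epsilon)|y_i|$, and use $x\log x\ge x-1$ with $x=(1+\epsilon)^2$. For large $N$, the truncation error on $\mathcal D$ is at most $e^{N(H-\epsilon^2)/2}$. The truncations lie in a space of dimension
\[
d_1d_2=\frac{n^2}4\big(\rho_u(p_0)+O(\epsilon)\big)\pi^2\varrho^4 ,
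\]
where $\pi^2\varrho^4$ is the volume of $\mathcal D$ in the original coordinates.

Reveal the points of a tuple in order. Call a point $p\in\mathcal D$ \emph{new} if some $F\in\mathcal F$ vanishes at the earlier points in $\mathcal D$ and has $|F(p)|^2\ge e^{N(H(p)-\epsilon^3)}$. If there are $l$ new points, the corresponding values $F_j(p_i)e^{-NH(p_i)/2}$ form a triangular matrix. Its determinant is at least $e^{-lN\epsilon^3/2}$ in modulus. Its entries are at most $e^{N\epsilon^3/2}$, and they are within $e^{-N\epsilon^2/2}$ of those of a matrix of rank $d_1d_2$. Comparing the two estimates gives
\[
l\le\frac{1+\epsilon}{1-\epsilon}\,d_1d_2+o(n^2).
\]

Let $A\subset\mathcal D$ be the set where the left side of \eqref{blow} is less than $H-\epsilon^3/2$. Its relative volume tends to zero with $\varrho$. For suitable $\epsilon$ and $\varrho$, therefore, $h\,\mu(\mathcal D\setminus A)$ exceeds our bound on $l$ by $2cn^2$.

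Given a small $\delta>0$, approximate $\mathcal D\setminus A$ by a finite union $A'$ of open boxes, with $\mathrm{vol}(A'\cap A)\le\delta$. Every tuple with empirical measure near $\mu$ has at least $cn^2$ points in $A'$ that are not new.

The set of points of $A'$ that would fail to be new at step $j$ depends only on the earlier points. For a tuple in $\mathcal T_n(U)$, it is contained in $\{|P_Ge^{-nk_\varrho}|^2<e^{N(H-\epsilon^3)}\}$. So its volume is at most $2\delta$ when $U$ is small. Integrating one point at a time, these tuples have measure at most $C^h(C\delta)^{cn^2}$. Since $c$ is independent of $\delta$, we get a contradiction as $\delta\to0$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{up}]
Fix a slice. Write the right side of \eqref{pf} as an integral over $h$ points of $\mathcal C_+$ and one point on each of $r-1$ boundary circles, and move the absolute value inside.

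Where the integrand is nonzero, evaluation at these points is injective on $V$. The points then determine the curve. By \eqref{sov} and the area formula, the interior points contribute at most $\mm^h(\mathcal T_n(U))/h!$.

A boundary point $(e^{i\theta},e^{i\theta/2}\lambda)$ contributes the measure $d\theta\,d\lambda/|E|$. The number $\lambda$ is within $CR|E|$ of one of the fixed eigenvalues at the nearest $\zeta_k$, so this measure has mass at most $Cn$. Thus
\[
\int\kappa\,\mathcal V\,dQ\le(Cn)^n\,\frac{\mm^h(\mathcal T_n(U))}{h!},
\]
where we integrate over the polynomials in the slice that come from our event.

By \eqref{kahan}, shrinking $U$ forces $\tr GG^*$ to be near $m_2(u)$. It also forces the three spectra to be near $\nu_{\zeta_k}$. The usual truncation of the logarithm then bounds $n^{-2}\log|\mathrm{Van}(\lambda^{(k)})|$ asymptotically by $\frac12\Sigma(\nu_{\zeta_k})$. Now apply \eqref{van} and Lemmas \ref{cap} and \ref{sanov}.
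\end{proof}

\section{The lower bound}\label{lower}

\subsection{Outline}

We allow a smooth perturbation of the potential, which will be needed for Theorem \ref{flat}.

\begin{proposition}\label{low}
Let $x$ be a matrix, and suppose $u_0=u_{x+\sqrt t\cc}$ has $\int\rho_{u_0}=1$. Let $\psi\in C_c^\infty(\B)$ be such that $u=u_0+\psi$ is strictly plurisubharmonic on $\B$. For every neighborhood $U$ of $u$,
\[
\frac1{n^2}\log\Pp(u_G\in U)\ge a_n-\I_E(u)-o(1).
\]
\end{proposition}

We start with a hyperbolic polynomial close to $e^{nu/2}$ in size. We force it through $m$ prescribed points of $\B$, by a correction that is exponentially small outside $\B$. We will have $g-2m=o(n^2/\log n)$, so a polynomial loss in each remaining direction is harmless.

Extend $u$ to $\C^2$ by symmetry, and write $\rho=\rho_u$ and $\ee=e^{nu/2}$. The notation $f\preceq f'$ means that $|f|\le e^{n^{1-c}}|f'|$ for some $c>0$ and all large $n$. The constants are uniform over all objects constructed below. Take $G_n$, $R$, $\Pi$ and $\gamma$ from Lemma \ref{sample}, applied to $u_0$, and put $P_n=P_{G_n}$.

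Let $\B_\delta=\{p\in\B:d(p)>\delta\}$. By Lemma \ref{reg}(4), we can take $\delta$ to be a negative power of $\log n$ such that $\int_{\B\setminus\B_{4\delta}}\rho\le\log^{-2}n$. On $\B_\delta$, the second and third derivatives of $u$, its inverse Hessian, and $1/|E|$ are bounded by powers of $\log n$. Choose a cutoff $\chi$, supported in $\B_\delta$ and equal to one on $\B_{2\delta}$. For a suitable negative power $\theta$ of $\log n$, the weight
\[
w=u-\theta(1-\chi)
\]
is plurisubharmonic on $\C^2$ and satisfies the same bounds on $\B_\delta$.

The entire functions in $L^2(e^{-nw})$ are the polynomials of degree at most $n-3$. The map $Q\mapsto Q^\sigma$ is an isometry onto the space with the reflected weight. The submean inequality and H\"older continuity show that
\begin{equation}\label{ptwise}
\|Q\|_{L^2(e^{-nw})}\preceq1\quad\Longrightarrow\quad Q\preceq e^{nw/2},\quad Q^\sigma\preceq e^{-n\theta/2}\ee\quad\text{on }\Pi .
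\end{equation}

By compactness and Hartogs' lemma, we can fix finitely many \emph{test balls} in $\Pi$ with the following property. Suppose a hyperbolic $P$ has its boundary roots in $|z|\le R$, that $P\preceq\ee$ on $\Pi$, and that $\ee\preceq P$ at a point within $1/n$ of each test ball. Then $u_P\in U$ for large $n$. We take each closed test ball to be either inside $\B$ or disjoint from $\overline\B$.

\subsection{Starting polynomials}

Let $T$ be the set of points $(\zeta,z)$ with $|\zeta|=1$ and $z\in\zeta^{1/2}\mathbb R$ whose distance in $z$ to the roots of $P_n$ lies in $[\gamma/8,\gamma/4]$. At a root $\lambda_j$ with $|\zeta|=1$, Lemma \ref{sample} gives
\[
\sum_{k\ne j}\log\Big(1+\frac{\eta^2}{|\lambda_j-\lambda_k|^2}\Big)\le Cn\log n\,\big(u_{G_n}^{2\eta}-u_{G_n}^\eta\big)(\zeta,\lambda_j)\le n^{1-c}.
\]
Hence
\begin{equation}\label{deriv}
\ee\preceq\partial_zP_n\text{ at the boundary roots},\qquad\ee\preceq P_n\text{ on }T.
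\end{equation}

Call a real monic polynomial $P$ of degree $n$ \emph{adapted} if
\begin{itemize}
\item[(A1)] $P\preceq\ee$ on $\Pi$;
\item[(A2)] $P/P_n=1+o(1)$ uniformly on $T$;
\item[(A3)] $\ee\preceq P$ at a point of each test ball outside $\B$.
\end{itemize}
By (A2) and sign changes, $P$ is strictly hyperbolic. Conditions (A2) and (A3) survive the addition of any real polynomial that is $\preceq e^{-n\theta/2}\ee$ on $\Pi\setminus\B$.

\begin{lemma}\label{start}
The slices containing an adapted polynomial include a set whose measure, for $\prod_k|\mathrm{Van}(\lambda^{(k)})|\,d\lambda$, is at least
\[
\exp\Big(\frac{n^2}2\sum_k\Sigma(\nu_{\zeta_k})-o(n^2)\Big).
\]
\end{lemma}

\begin{proof}
First take $\psi=0$. Then $P_n$ is adapted, by Lemma \ref{sample}. Compress $z-(G_n)_\zeta$ to the orthogonal complement of two consecutive eigenvectors of $(G_n)_{\zeta_k}$. The determinant is a real polynomial of degree $n-2$, bounded by $\eta^{-2}\exp(nu_{G_n}^\eta/2)\preceq\ee$. Multiply it by $E/(\zeta-\zeta_k)$ and by a phase that makes the product real.

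To first order, adding this polynomial to $P_n$ moves the two chosen eigenvalues in opposite directions and fixes the rest of the three spectra. The two further directions $(a+\bar a\zeta)\partial_zP_n$ translate the spectra, and are also $\preceq\ee$. Add these $3n-1$ polynomials to $P_n$ with coefficients at most $e^{-n\theta}$. The results are adapted. Their restrictions to $E=0$ fill a parallelepiped of measure $e^{-o(n^2)}\prod_k|\mathrm{Van}(\lambda^{(k)})|$, where $\lambda^{(k)}$ are the spectra for $P_n$. By \eqref{deriv} and continuity of $u$,
\[
n^{-2}\log|\mathrm{Van}(\lambda^{(k)})|\ge\tfrac12\Sigma(\nu_{\zeta_k})-o(1).
\]

For general $\psi$, let $P$ be adapted to $u_0$. Take $\chi_1\in C_c^\infty(\B)$ equal to one near the support of $\psi$. H\"ormander's estimate \cite{Hor} solves $\bar\partial f=(P/E)\bar\partial\chi_1$ with $\|f\|_{L^2(e^{-nw})}\preceq1$. Then $Q=\chi_1P/E-f$ is a polynomial of degree at most $n-3$. On $\Pi$,
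\[
P-E(Q+Q^\sigma)=(1-\chi_1)P+E(f+f^\sigma).
\]
The argument for \eqref{ptwise} shows that this polynomial is adapted to $u$. It lies in the same slice as $P$.
\end{proof}

\subsection{Interpolation}

\begin{lemma}\label{points}
There are $m=\frac{n^2}4(1+O(\log^{-2}n))$ and a set $\mathcal S\subset\B_{3\delta}^m$ with
\[
\mm^m(\mathcal S)\ge\exp\Big(-\frac{n^2}4\int\rho\log(\rho|E|^2)-o(n^2)\Big)
\]
and the following property. Every tuple $(p_i)\in\mathcal S$ can be enlarged, by one point in each test ball inside $\B$, so that there are polynomials $L_i$ with
\[
L_i(p_j)=\delta_{ij}\,\ee(p_i),\qquad\|L_i\|_{L^2(e^{-nw})}\preceq1 .
\]
\end{lemma}

\begin{proof}
Let $K$ be the reproducing kernel of the polynomials in $L^2(e^{-nw})$. On $\B_{3\delta}$,
\begin{equation}\label{berg}
K(p,p)e^{-nw(p)}=\frac{n^2}4\rho(p)\big(1+O(n^{-1/6})\big).
\end{equation}
This is the peak section estimate of \cite{Tian}, and we recall why it is uniform here. On the ball of radius $n^{-2/5}$ about $p$, the function $nw$ is a positive Hermitian form plus the real part of a holomorphic quadratic, up to an error $n^{-1/5}\log^Cn$. The Gaussian submean inequality gives the upper bound. For the lower bound, cut off the model Gaussian and correct it by H\"ormander's estimate. The correction has relative norm $O(e^{-n^{1/6}})$.

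For a finite configuration, let $\mathcal G=\det K(p_i,p_j)/\prod_iK(p_i,p_i)$. This is the Gram determinant of unit vectors. It is at most one, and it does not decrease when a point is removed.

The determinantal process with kernel $K$ has $g$ points and satisfies $\E[\mathcal G^{-1}]\le g^g/g!\le e^g$. Its number of points in a set is a sum of independent Bernoulli variables. So there is a realization with $\mathcal G\ge e^{-2g}$ in which every cube of a grid of mesh $n^{-1/4}$ in $\B_{3\delta}$ contains $\frac{n^2}4(1+O(n^{-1/6}))\int_{\rm cube}\rho$ points. Keep the points $x_1,\dots,x_M$ lying in $\B_{4\delta}$. Then $M=\frac{n^2}4(1+O(\log^{-2}n))$.

Choose $p_i$ independently and uniformly in the balls of radius $n^{-1/5}$ about $x_i$. The function $\log\det K(p_i,p_j)$ is plurisubharmonic, so its mean is at least its value at $(x_i)$. By \eqref{berg}, the mean of $\log K(p_i,p_i)$ exceeds $\log K(x_i,x_i)$ by at most $n^{3/5}\log^Cn$. Hence $\mathcal G(p)\ge\exp(-n^{2.7})$ with probability at least $1/2$.

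Permute the $p_i$ at random. Their density with respect to $\mm^M$ is
\[
\frac{\operatorname{per}\big(1_{|p_j-x_i|<n^{-1/5}}\big)}{M!\,v^M}\prod_j|E(p_j)|^2,
\]
where $v$ is the volume of one ball. The $j$th row sum of this matrix is at most $(1+o(1))\frac{n^2}4\rho(p_j)v$. By Bregman's inequality \cite{Bre} and Stirling's formula, the density is at most
\[
e^{o(n^2)}\prod_j(\rho|E|^2)(p_j)=\exp\Big(\frac{n^2}4\int\rho\log(\rho|E|^2)+o(n^2)\Big).
\]
This gives the required lower bound on the measure of the good $M$-tuples.

In a good tuple, repeatedly remove a point whose unit kernel vector has squared distance less than $\exp(-n^{0.8})$ from the span of the others. Each removal increases $\log\mathcal G$ by at least $n^{0.8}$, so there are at most $n^{1.9}$ removals. The dual basis for the remaining points provides the $L_i$.

Keep $m=M-\lceil n^{1.95}\rceil$ of these points, and one more in each test ball inside $\B$. Let $\mathcal S$ consist of all $m$-tuples obtained this way. Passing from $M$-tuples to $m$-tuples costs at most a factor $\binom Mm\mm(\B_\delta)^{M-m}=e^{o(n^2)}$.
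\end{proof}

Fix an adapted polynomial $P_0$ and a tuple in $\mathcal S$. For complex coefficients $y_i$, let $Q=\sum_iy_iL_i$. By \eqref{ptwise}, the real polynomial $Q+Q^\sigma$ takes at $p_j$ the value
\[
\ee(p_j)\big(y_j+O(e^{-n\theta/3}\|y\|_\infty)\big).
\]
So we can interpolate arbitrary values by elements of $V$, with the same bounds. We obtain an adapted polynomial $P_1\in P_0+EV$ that vanishes at $p_1,\dots,p_m$ and equals $\ee$ at the additional points.

The space $V_p=\{Q\in V:Q(p_i)=0,\ i\le m\}$ has dimension $k=g-2m=O(n^2/\log^2n)$.

\subsection{The remaining directions}

For a large constant $A$, define on $\Pi$
\[
\ww(p)=\max_{p'\in\Pi}|P_1(p')|\,e^{-n^A|p-p'|},\qquad\|Q\|_*=\sup_\Pi\frac{|Q|}{\ww}.
\]
Then $|P_1|\le\ww\preceq\ee$, and $\log\ww$ is $n^A$-Lipschitz.

\begin{lemma}\label{complete}
Let $P=P_1+EQ'$ with $Q'\in V_p$ and $\|Q'\|_*\le1/4$. Then $P$ is strictly hyperbolic, its boundary roots are within $\gamma/4$ of those of $P_n$, and $u_P\in U$. If its curve is smooth, then
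\begin{equation}\label{normcomp}
\|Q\|_*\le n^C\|Q\|_P
\end{equation}
for all complex polynomials $Q$ of degree at most $n-3$.
\end{lemma}

\begin{proof}
By Theorem \ref{density} and compactness, $P_1=P_{G'}$ for some $G'$ with $\|G'\|\le R$. Let $p\in T$ be at distance exactly $\gamma/4$ from the roots of $P_n$. It is at distance at least $\gamma/8$ from the spectrum of the normal matrix $G'_\zeta$. Hence $|P_1(p')|\le|P_1(p)|e^{Cn|p-p'|/\gamma}$, and so $\ww(p)=|P_1(p)|$ if $A$ is large. Since $|P-P_1|\le\ww/2$, the signs of $P$ and $P_1$ agree at these points. This locates the roots.

Clearly $P\preceq\ee$. At a test point $p$, the maximum defining $\ww(p)$ is attained at some $p'$ within $1/n$ of $p$. There $\ww(p')=|P_1(p')|\ge|P_1(p)|$, so $|P(p')|\ge|P_1(p)|/2$. Thus $u_P\in U$.

Apply Markov's inequality for polynomials on the intersection of $\Pi$ with a ball of radius $n^{-A}$ about a maximum point of $|Q|/\ww$. It gives $\|Q\|_*\le n^C\int_\Pi|Q|/\ww$. Since $|P|\le2\ww$, partial fractions in $z$ give
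\[
\int_\Pi\frac{|Q|}\ww\le2\int_\Pi\Big|\frac QP\Big|\le C\int_{\mathcal C_+}|e_p(Q)|\,d^2\zeta\le C\sqrt n\,\|Q\|_P.\qedhere
\]
\end{proof}

\begin{lemma}\label{angles}
For a smooth curve as in Lemma \ref{complete}, we have $\kappa\le n^{Cn}$ and $c_j\ge n^{-C}$ for all $j$. At least $m-r$ of the $c_j$ exceed $1-n^{-10}$.
\end{lemma}

\begin{proof}
The boundary roots are $\gamma/2$-separated. So the part of $\mathcal C_+$ over $1-n^{-C}\le|\zeta|\le1$ is unbranched, and it consists of collars of the boundary circles. Comparing the products of root differences with those of $P_n$, and using \eqref{deriv}, we get $\ee\preceq P_z$ on the collars. Testing Dirichlet's principle with cutoffs in the collars gives $\kappa\le n^{Cn}$.

Let $\xi$ be a closed real one-form on $\mathcal C_+$ with zero boundary periods. On each collar it has a primitive of mean zero. Subtract the differential of a cutoff of these primitives. We get a closed form $\tilde\xi$ that vanishes near the boundary and satisfies
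\[
\|\tilde\xi-\xi\|\le n^C\|\xi\|_{L^2(\text{collars})}.
\]
Its relative cohomology class is an element $\xi^\flat\in V$ with $\|\xi^\flat\|_P\le\|\tilde\xi\|$.

If $Q\perp\ker\beta$, then $\xi=*\alpha_Q$ has zero boundary periods. Stokes' theorem gives $\beta(Q,\xi^\flat)=\|Q\|_P^2$. Hence every $c_j$ is at least $n^{-C}$.

Next let $Q=\sum_{i\le m}y_iL_i$, and impose the $r-1$ complex conditions that $\omega_Q$ have zero boundary periods. By \eqref{normcomp}, $\|y\|_\infty\preceq\|Q\|_P$. By \eqref{ptwise}, the norm of $\omega_Q$ on the collars is at most $e^{-n\theta/3}\|y\|_\infty$. Apply the construction above to $\xi=\re\omega_Q$ and $*\xi=\im\omega_Q$. Then $\beta(\xi^\flat,(*\xi)^\flat)=\|\xi\|^2$, and both arguments have norm at most $\|\xi\|$, up to relative errors $e^{-n\theta/4}$. The elements $\xi^\flat$ form a real subspace of dimension at least $2(m-r)$. The min-max principle gives the last claim.
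\end{proof}

\begin{proof}[Proof of Proposition \ref{low}]
Fix a slice containing an adapted polynomial. Let $U'$ be the set of $P\in\mathcal H_n$ in this slice that satisfy the conclusions of Lemma \ref{angles}, have $u_P\in U$, and have boundary roots within $\gamma/4$ of those of $P_n$. Give it the Riemannian metric $\|\cdot\|_P$. Singular curves form a lower-dimensional semialgebraic subset of almost every slice, and may be ignored in the integrals below.

By \eqref{normcomp}, for almost every tuple in $\mathcal S$, the curves of $U'$ through that tuple have $k$-dimensional volume at least $n^{-Ck}$. The coarea formula and \eqref{sov} give
\begin{equation}\label{coarea}
n^{-Ck}\,\mm^m(\mathcal S)\le\int_{U'}d\mathrm{vol}_P\int_{\mathcal C_+^m}\Big\|\bigwedge_{i=1}^m\re e_{p_i}\wedge\im e_{p_i}\Big\|_P\prod_id^2\zeta(p_i).
\end{equation}

Extend the inner product to $V\otimes\C$. The inner integrand is at most $2^{-m}\|\bigwedge_ie_{p_i}\|^2$. By Cauchy--Binet, the inner integral is at most $m!$ times the $m$th elementary symmetric function of the eigenvalues of $\frac12\int_{\mathcal C_+}e_p\otimes\bar e_p\,d^2\zeta$.

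These eigenvalues are the numbers $(1\pm c_j)/2$, together with $1/2$ repeated $r-1$ times. All lie in $[0,1]$, and at least $m-r$ of them are at most $n^{-10}$. The symmetric function is therefore at most
\[
\sum_{l\ge0}(mn^{-10})^l\,g^{k+r+l}\le2g^{k+r}=e^{o(n^2)}.
\]

Lemma \ref{angles} and \eqref{hodge} also give $\mathcal V\,dQ\ge e^{-o(n^2)}d\mathrm{vol}_P$ on $U'$. Since $h!/m!=e^{o(n^2)}$, we conclude from \eqref{coarea} that
\[
\int_{U'}\mathcal V\,dQ\ge e^{-o(n^2)}\,\frac{\mm^m(\mathcal S)}{h!}.
\]
On $U'$ we have $\tr GG^*=m_2(u)+o(1)$. Lemmas \ref{start} and \ref{points} now complete the proof.
\end{proof}

\section{Arbitrary potentials}\label{general}

\subsection{The normalization}

We compute the example $x=0$, $t=1$. With $s=1+|\zeta|^2$ and $y=|\lambda|^2/s$, we have $\Xi=\{y<1\}$ and $\Psi=\log s-1+y$ on $\Xi$. Hence
\[
D_\Psi=\frac{1-y}{s^3},\qquad J=\frac{(1-|\zeta|^2)^2}{s^2},\qquad D_u\circ\Theta=\frac{1-y}{s(1-|\zeta|^2)^2}.
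\]
Thus $\rho_u$ has mass one. Under this measure, $y$ has density $2(1-y)$ on $[0,1]$, the variable $|\zeta|^2$ has density $2/s^2$, and $\arg\zeta$ is uniform and independent of $|\zeta|$. We find
\[
\int\rho_u\log D_u=3\log2-\tfrac32,\qquad\int\rho_u\log|E|^2=0 .
\]
The boundary measures are semicircular of variance two, so $\Sigma(\nu_\zeta)=\frac12\log2-\frac14$ and $m_2=1$. Therefore $\I_E(u_\cc)=0$. Since $u_G\to u_\cc$ in probability, Propositions \ref{up} and \ref{low} show that $a_n\to0$.

Define
\[
I_+(u)=-\inf_{U\ni u}\limsup_n\frac1{n^2}\log\Pp(u_G\in U),
\]
and define $I_-$ in the same way with $\liminf$. These functions are lower semicontinuous, and $I_+\le I_-$.

We will use the following observation about noise. Suppose sets $\mathcal A_n$ of matrices of norm at most $R$ have $*$-distributions converging uniformly to that of $x$, and $\Pp(\mathcal A_n)\ge e^{-n^2(J+o(1))}$ along a subsequence. For every neighborhood $U$ of $u_{x+\sqrt t\cc}$, we then have
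\begin{equation}\label{noise}
\limsup_n\frac1{n^2}\log\Pp\big(u_G\in U,\ \|G\|\le R+3\sqrt t\big)\ge-J-t .
\end{equation}
Indeed, let $G$ be uniform on $\mathcal A_n$. The density of $G+\sqrt t\Gamma$ is at most $1/\mathrm{vol}(\mathcal A_n)$. By \eqref{lln}, this matrix lies in the stated set, with second moment $\tau(x^*x)+t+o(1)$, with probability tending to one. Comparing volumes and Gaussian densities gives \eqref{noise}.

Similarly, the density of $x_n+\sqrt t\Gamma$ is at most $e^{Cn^2}$ times the Ginibre density on bounded sets. So \eqref{lln} and Proposition \ref{up} show that $\I(u)<\infty$, and in particular $\int\rho_u=1$, for every regular $u$.

Proposition \ref{low} now applies to every matrix $x$. Average over $\vartheta$, and approximate an embeddable $x$ by matrices using Lemma \ref{reg}(5). We obtain
\begin{equation}\label{lowreg}
I_-(u+\psi)\le\I(u+\psi)
\end{equation}
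for every regular $u$ and every $\psi\in C_c^\infty(\B)$ that preserves strict plurisubharmonicity.

\subsection{Condition numbers}

Let $O_j(\zeta)$ be the squared norm of the spectral projection for the $j$th eigenvalue of $G_\zeta$.

\begin{lemma}\label{overlap}
If the density of $G$ is a function of $P_G$, then
\[
\E\int_{|\zeta|<1}\sum_jO_j(\zeta)\,d^2\zeta\le\pi n^2 .
\]
\end{lemma}

\begin{proof}
Mark an eigenvalue $\lambda$ of $G$. Using its right or its left eigenvector, we can write $G$, up to a unitary conjugation, as
\[
\begin{pmatrix}\lambda&y^*\\0&G'\end{pmatrix}\quad\text{or}\quad\begin{pmatrix}\lambda&0\\y&G'\end{pmatrix}.
\]
Both decompositions have Jacobian proportional to $|\det(\lambda-G')|^2$. The two displayed matrices have the same polynomial $P$. So exchanging them preserves the law of the marked matrix.

For the second matrix, $O=1+|(\lambda-G')^{-1}y|^2$. For the first, the right eigenvector of $G_\zeta$ is $(1,\zeta(\lambda-G')^{-1}y)+O(\zeta^2)$. Let $\mathbf r_j(\zeta)\in\mathbb P^{n-1}$ denote the eigenlines, and measure derivatives in the Fubini--Study metric. We have shown that
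\[
\E\sum_jO_j(0)=n+\E\sum_j|\mathbf r_j'(0)|^2 .
\]
Apply this to $G+\zeta_0G^*$, whose density is again a function of its own polynomial. We get
\[
\E\sum_jO_j(\zeta_0)=n+(1-|\zeta_0|^2)^2\,\E\sum_j|\mathbf r_j'(\zeta_0)|^2 .
\]
The eigenline map $\mathcal C\to\mathbb P^{n-1}$ is given by a column of the adjugate matrix. Its degree is at most $n(n-1)$, so its area is at most $\pi n(n-1)$. Integrate over $\zeta_0$.
\end{proof}

Regard $\ell_\phi(u_G)$ as a function of $G$. We claim that it is locally in $H^1$, that its Laplacian is locally integrable, and that
\begin{equation}\label{lap}
|\nabla\ell_\phi|^2+|\Delta\ell_\phi|\le C_\phi\Big(n+\frac1n\int_{|\zeta|<1}\sum_jO_j\,d^2\zeta\Big).
\end{equation}
It suffices to treat the integral over $z$ at fixed $\zeta$. The gradient bound follows from $|\nabla\lambda_j|^2\le CO_j$.

Where the eigenvalues are simple, $\int\phi q^2\,d^2z\to\pi n^{-2}\sum_j\phi(\lambda_j)O_j$ as $\eta\to0$. So \eqref{pde} and \eqref{cauchy} give the Laplacian bound there. They also show that our continuous function is subharmonic after adding a quadratic. Its Laplacian therefore cannot charge the set of matrices with a multiple eigenvalue, which has real codimension two and is polar. This proves \eqref{lap}.

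\subsection{Regularizing a rare event}

\begin{proposition}\label{approx}
Suppose $J=I_+(u)<\infty$. For every neighborhood $U$ of $u$ and every $\epsilon>0$, there are a regular $v\in U$ and a number $R'$ such that
\[
\limsup_n\frac1{n^2}\log\Pp(u_G\in U',\ \|G\|\le R')\ge-J-\epsilon
\]
for every neighborhood $U'$ of $v$. If $u$ is bounded, $R'$ can be chosen independently of $U$ and $\epsilon$.
\end{proposition}

\begin{proof}
We may assume that $\epsilon<1$ and that $U$ is defined by $|\ell_j-\ell_j(u)|<2\delta$, for finitely many $\ell_j=\ell_{\phi_j}$. Let $F\ge0$ be a smooth function of the $\ell_j(u_G)$. We require it to vanish near $u$, and to equal $J+2$ when some $|\ell_j-\ell_j(u)|\ge\delta$. Choose $K$ with $\Pp(\tr GG^*>K)\le e^{-n^2(J+2)}$.

Let $N$ be a large parameter. Let $f_0$ be a smooth function with values in $[0,1]$, equal to zero on $[1-R,R-1]$ and to one outside $[-R,R]$, with derivatives bounded independently of $R$. Put
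\[
F_0=\tr f_0(\re G)+\tr f_0(\im G).
\]
Choose $R\ge2$ so that $NF_0\le\epsilon/4$ whenever $\tr GG^*\le K$ and $u_G$ is sufficiently close to $u$. This is always possible, by Chebyshev's inequality. If $u$ is bounded, \eqref{kahan} allows us to take $R$ depending only on $u$.

Let $\mathbb Q$ be the probability measure proportional to $e^{-n^2(F+NF_0)}\Pp$. Along a subsequence, its normalizing constant is at least $e^{-n^2(J+\epsilon/2)}$. Thus $\mathbb Q\le e^{n^2(J+\epsilon/2)}\Pp$. With $\mathbb Q$-probability tending to one, we have $F+NF_0\le J+1$ and $\tr GG^*\le K$.

The Lebesgue density $e^{-W}$ of $\mathbb Q$ is a function of $P_G$. Also $|\Delta F_0|\le Cn$. Integration by parts with cutoffs, Lemma \ref{overlap} and \eqref{lap} give
\[
\E_{\mathbb Q}|\nabla W|^2\le2\,\E_{\mathbb Q}|\Delta W|\le CNn^3,
\]
with $C$ independent of $N$ and $R$.

Put $t=N^{-2}$. By Lemmas \ref{weg} and \ref{reg}(2), there is a set $\mathcal A_n$ with $\mathbb Q(\mathcal A_n)\ge1/2$ on which
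\begin{gather*}
\tr GG^*\le K,\qquad F_0\le\frac{J+1}N,\\
|\ell_j(u_{G+\sqrt t\cc})-\ell_j(u)|\le\delta+CN^{-1/3}.
\end{gather*}

We now truncate. Let $f(y)=y$ for $|y|\le R$, and $f(y)=\operatorname{sgn}(y)(2R-R^2/|y|)$ otherwise. Put $\tilde G=f(\re G)+if(\im G)$. This map is injective, does not decrease the Gaussian density, and satisfies $\|\tilde G\|\le4R$.

The divided difference of $f$ at $y,y'$ is at least $\min(1,R/|y|)\min(1,R/|y'|)$. On $\mathcal A_n$, at most $Cn/N$ eigenvalues of $\re G$ and $\im G$ lie outside $[-R,R]$. By Jensen's inequality and the second moment bound, the Jacobian of the truncation is at least $\exp(-Cn^2N^{-1}\log N)$.

Also, $G-\tilde G$ has rank at most $Cn/N$. By interlacing and the second moment bound, replacing $G$ by $\tilde G$ changes $\ell_j(u^\eta_{G+\sqrt t\cc})$ by at most $CN^{-1}\log N$ when $\eta=N^{-2}$. By Lemma \ref{reg}(1), the same bound holds at $\eta=0$.

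Fix $N$ large. The truncated set has $\Pp$-probability at least $e^{-n^2(J+3\epsilon/4)}$ along our subsequence. By compactness of the space of norm-bounded $*$-distributions, it has subsets of the same exponential order of probability whose $*$-distributions converge uniformly, along a further subsequence, to that of some $x$. Then $v=u_{x+\sqrt t\cc}$ lies in $U$, by Lemma \ref{reg}(1) and the estimates above. Apply \eqref{noise}, with $R'=4R+3$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
By \eqref{lowreg} and lower semicontinuity, $I_-\le I$. Propositions \ref{approx} and \ref{up} produce regular $v$ arbitrarily close to $u$ with $\I(v)\le I_+(u)+\epsilon$. Thus $I\le I_+$, and the three functions agree. Together with exponential tightness, this gives the large deviation principle with a good rate function \cite[Theorem 4.1.11 and Lemma 1.2.18]{DZ}.

If $u$ is bounded, then $R'$ is fixed in Proposition \ref{approx}. Every neighborhood of $u$ is a neighborhood of some such $v$, so Proposition \ref{up} applies at $u$ itself and gives $\I(u)\le I(u)$. For regular $u$, the reverse inequality is \eqref{lowreg}.
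\end{proof}

\section{Free entropy and scalar curvature}

\begin{proof}[Proof of Corollary \ref{real}]
Each matrix $\alpha_jA+\beta_jB$ is a scalar multiple of $G_\zeta$ for some $|\zeta|=1$. The boundary measures are continuous on every $\mathcal X_K$, and the exponential rate of $\Pp(u_G\notin\mathcal X_K)$ tends to $-\infty$ as $K\to\infty$. So the contraction principle applies. The last statement is Varadhan's lemma.
\end{proof}

\begin{proof}[Proof of Theorem \ref{flat}]
Put $x=a+ib$. The microstates of $x$ have Ginibre probability with exponential rate $\chi(a,b)-\log\pi-\tau(x^*x)$. Apply \eqref{noise} to them and let $t\to0$. By Lemma \ref{reg}(2) and lower semicontinuity,
\begin{equation}\label{ent}
\I(u)\le I(u)\le\tau(x^*x)+\log\pi-\chi(a,b).
\end{equation}
This proves Point 1.

In Point 2, $u$ is regular and $a,b$ are free. So $\chi(a,b)=\chi(a)+\chi(b)$ \cite{V2}. By \cite{BAG}, the right side of \eqref{ent} is then the rate for the two independent matrices $\re G$ and $\im G$ to have the spectral measures of $a$ and $b$. By Corollary \ref{real}, it is at most $I(v)$ for every $v$ with those two boundary measures. Taking $v=u$ gives equality in \eqref{ent}.

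Now take $v=u+\epsilon\psi$, with $\psi\in C_c^\infty(\B)$ and $\epsilon$ small of either sign. By \eqref{lowreg},
\[
\I(u+\epsilon\psi)\ge I(u+\epsilon\psi)\ge I(u)=\I(u).
\]
Only the entropy term of \eqref{rate} depends on $\epsilon$. The cofactor matrix $D_uu^{j\bar k}$ is divergence free. Two integrations by parts therefore give
\[
0=\frac d{d\epsilon}\Big|_{\epsilon=0}\int D_{u+\epsilon\psi}\log D_{u+\epsilon\psi}
=\int\psi\,D_u\sum_{j,k}u^{j\bar k}\,\partial_j\bar\partial_k\log D_u .
\]
Since $\psi$ is arbitrary, the scalar curvature vanishes on $\B$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{BBH} A. S. Bandeira, M. T. Boedihardjo, and R. van Handel, Matrix concentration inequalities and free probability, \textit{Invent. Math.} \textbf{234} (2023).

\bibitem{Bea} A. Beauville, Determinantal hypersurfaces, \textit{Michigan Math. J.} \textbf{48} (2000).

\bibitem{BB} S. T. Belinschi and H. Bercovici, A property of free entropy, \textit{Pacific J. Math.} \textbf{211} (2003).

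\bibitem{BGH} S. Belinschi, A. Guionnet, and J. Huang, Large deviation principles via spherical integrals, \textit{Probab. Math. Phys.} \textbf{3} (2022).

\bibitem{BYZ} S. Belinschi, Z. Yin, and P. Zhong, The Brown measure of a sum of two free random variables, one of which is triangular elliptic, \textit{Adv. Math.} \textbf{441} (2024).

\bibitem{BAG} G. Ben Arous and A. Guionnet, Large deviations for Wigner's law and Voiculescu's non-commutative entropy, \textit{Probab. Theory Related Fields} \textbf{108} (1997).

\bibitem{BAZ} G. Ben Arous and O. Zeitouni, Large deviations from the circular law, \textit{ESAIM Probab. Statist.} \textbf{2} (1998).

\bibitem{Ber} R. J. Berman, Large deviations for Gibbs measures with singular Hamiltonians and emergence of K\"ahler--Einstein metrics, \textit{Comm. Math. Phys.} \textbf{354} (2017).

\bibitem{BCG} P. Biane, M. Capitaine, and A. Guionnet, Large deviation bounds for matrix Brownian motion, \textit{Invent. Math.} \textbf{152} (2003).

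\bibitem{Bre} L. M. Bregman, Some properties of nonnegative matrices and their permanents, \textit{Soviet Math. Dokl.} \textbf{14} (1973).

\bibitem{CW} A. Carbery and J. Wright, Distributional and $L^q$ norm inequalities for polynomials over convex bodies in $\mathbb R^n$, \textit{Math. Res. Lett.} \textbf{8} (2001).

\bibitem{CKMYZ} B. Collins, Y. Kitagawa, A. Miyagawa, W. Yuan, and P. Zhong, Brown measures and spectral convergence for arbitrary GUE polynomials, arXiv:2611.12785.

\bibitem{DZ} A. Dembo and O. Zeitouni, Large deviations techniques and applications, second edition, Springer, 1998.

\bibitem{GHR} A. Guionnet, J. Husson, and J. Reker, Large deviations for the largest eigenvalue of a polynomial in Gaussian matrices, arXiv:2610.25353.

\bibitem{GZ} A. Guionnet and O. Zeitouni, Large deviations asymptotics for spherical integrals, \textit{J. Funct. Anal.} \textbf{188} (2002).

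\bibitem{HH} B. C. Hall and C.-W. Ho, The Brown measure of the sum of a self-adjoint element and an imaginary multiple of a semicircular element, arXiv:2006.07168.

\bibitem{Hor} L. H\"ormander, $L^2$ estimates and existence theorems for the $\bar\partial$ operator, \textit{Acta Math.} \textbf{113} (1965).

\bibitem{Jek} D. Jekel, An elementary approach to free entropy theory for convex potentials, \textit{Anal. PDE} \textbf{13} (2020).

\bibitem{Kah} W. Kahan, Spectra of nearly Hermitian matrices, \textit{Proc. Amer. Math. Soc.} \textbf{48} (1975).

\bibitem{KO} R. Kenyon and A. Okounkov, Planar dimers and Harnack curves, \textit{Duke Math. J.} \textbf{131} (2006).

\bibitem{Mab} T. Mabuchi, K-energy maps integrating Futaki invariants, \textit{Tohoku Math. J.} \textbf{38} (1986).

\bibitem{NS} H. Narayanan and S. Sheffield, Large deviations for random hives and the spectrum of the sum of two random matrices, \textit{Ann. Probab.} \textbf{52} (2024).

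\bibitem{Nuij} W. Nuij, A note on hyperbolic polynomials, \textit{Math. Scand.} \textbf{23} (1968).

\bibitem{Skl} E. K. Sklyanin, Separation of variables: new trends, \textit{Progr. Theoret. Phys. Suppl.} \textbf{118} (1995).

\bibitem{Sn} P. \'Sniady, Random regularization of Brown spectral measure, \textit{J. Funct. Anal.} \textbf{193} (2002).

\bibitem{Tian} G. Tian, On a set of polarized K\"ahler metrics on algebraic manifolds, \textit{J. Differential Geom.} \textbf{32} (1990).

\bibitem{Vin} V. Vinnikov, Self-adjoint determinantal representations of real plane curves, \textit{Math. Ann.} \textbf{296} (1993).

\bibitem{V1} D. Voiculescu, The analogues of entropy and of Fisher's information measure in free probability theory, II, \textit{Invent. Math.} \textbf{118} (1994).

\bibitem{V2} D. Voiculescu, A strengthened asymptotic freeness result for random matrices with applications to free entropy, \textit{Int. Math. Res. Not.} (1998).

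\bibitem{Zh} P. Zhong, Brown measure of the sum of an elliptic operator and a free random variable in a finite von Neumann algebra, arXiv:2108.09844.

\end{thebibliography}
\end{document}
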